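\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{specthm}{Theorem}
\renewcommand{\thespecthm}{\Alph{specthm}}
\numberwithin{equation}{section}

\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gfd}{gfd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{S}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\lambda}
\newcommand{\ot}{\otimes}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}

\title[The Hochster--Roberts theorem in prime characteristic]{The Hochster--Roberts theorem in prime characteristic:\\ the exact threshold}
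\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple algebraic group of rank at least $2$ in characteristic $p$, and let $V$ be a Weyl module with large highest weight $\la$. We prove that $k[V]^G$ is Cohen--Macaulay if and only if $\pair{\la,2\rho^\vee}\le 2p-2$, and we prove the analogous statement for modules with a Weyl filtration. For all but finitely many pairs $(n,d)$ with $n\ge3$ and $d\ge4$, the ring of invariants of forms of degree $d$ in $n$ variables is Cohen--Macaulay if and only if $d(n-1)\le 2p-2$. One direction rests on a new criterion for a symmetric algebra to have a good filtration. The other uses the dimension count by which Garibaldi and Guralnick prove that representations are generically free.
\end{abstract}

\maketitle

Let $G$ be a connected reductive group over an algebraically closed field $k$, and let $V$ be a representation of $G$. In characteristic zero, the ring of invariants $k[V]^G$ is always Cohen--Macaulay, by the theorem of Hochster and Roberts \cite{HR}. That is, it is a free module over a polynomial subring, a fact on which much of the structure theory and most computations of invariants depend.

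One would like to know, for a given $V$, in which characteristics $p$ this remains true. It cannot always be true. Kemper \cite{Kemper} showed that every reductive group that is not linearly reductive has a representation whose invariants are not Cohen--Macaulay, and Kohls \cite{Kohls} showed that the gap between dimension and depth is unbounded. Their representations are built for the purpose out of a nonzero cohomology class. In the other direction, Hashimoto \cite{Hashimoto} proved that $k[V]^G$ is strongly $F$-regular, hence Cohen--Macaulay, whenever $k[V]$ has a good filtration. By an argument of Andersen and Jantzen \cite[4.3]{AJ}, this applies if $V$ has a Weyl filtration and $p>\dim V$. For a typical representation, such as the forms of degree $d$ in $n$ variables, these results leave open the primes up to a bound of the order of $\dim V$.

In this paper we settle the question for large representations with a Weyl filtration and for large spaces of forms. The answer depends on the \emph{height}
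\[
\hgt V:=\max\{\pair{\sigma,2\rho^\vee}\mid \text{$\sigma$ is a weight of $V$}\},
\]
where $2\rho^\vee$ is the sum of the positive coroots. (This is the invariant used by Serre \cite{Serre} in the study of complete reducibility.)

\begin{specthm}\label{MT}
For each irreducible root system of rank at least $2$ there is a constant $N$ with the following property. Let $G$ be a simple group with that root system, in any characteristic $p>0$, and let $V$ be a representation of $G$ with a Weyl filtration and $\hgt V\ge N$. Then the following are equivalent:
\begin{enumerate}
\item\label{MT.ht} $\hgt V\le 2p-2$;
\item\label{MT.good} $k[V]$ has a good filtration;
\item\label{MT.F} $k[V]^G$ is strongly $F$-regular;
\item\label{MT.CM} $k[V]^G$ is Cohen--Macaulay.
\end{enumerate}
\end{specthm}

Because $N$ does not depend on $p$, this answers the question in every characteristic for all but finitely many Weyl modules of each such $G$. The space of forms of degree $d$ has height $d(n-1)$. It need not have a Weyl filtration when $p\le d$, but the answer for it is the same.

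\begin{specthm}\label{forms}
Let $V$ be the space of forms of degree $d\ge4$ in $n\ge3$ variables, in any characteristic $p>0$. Suppose that
\[
\binom{n+d-2}{d-1}\ge dn^2\min(n,d),\tag{$*$}
\]
which excludes only finitely many pairs $(n,d)$. Then $k[V]^{\SL_n}$ is Cohen--Macaulay if and only if $d(n-1)\le 2p-2$.
\end{specthm}

The positive half of both theorems requires no largeness hypothesis. Write $h$ for the largest Coxeter number of a simple factor of $G$.

\begin{specthm}\label{positive}
Let $G$ be a connected reductive group in characteristic $p\ge h$, and let $V$ be a representation with a Weyl filtration. If $\hgt V\le 2p-2$, then $k[V]$ has a good filtration, and $k[V]^G$ is strongly $F$-regular and Cohen--Macaulay.
\end{specthm}

Table \ref{examples} gives some instances. In each of them the good filtration also shows that $k[V]^G$ has the same Hilbert series as in characteristic zero.

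\begin{table}[htb]
\begin{tabular}{cl|ccc}
$G$&$V$&$\dim V$&$\hgt V$&primes covered\\ \hline\hline
$\SL_3$&quartic forms&15&8&$p\ge5$\\
$\SL_4$&quartic forms&35&12&$p\ge7$\\
$\SL_5$&quintic forms&126&20&$p\ge11$\\
$\SL_6$&cubic forms&56&15&$p\ge11$\\
$(\SL_n)^3$&$k^n\ot k^n\ot k^n$&$n^3$&$3n-3$&$2p\ge 3n-1$
\end{tabular}
\caption{Some representations to which Theorem \ref{positive} applies.}\label{examples}
\end{table}

Some largeness hypothesis is needed for the converse. For example, $\mathfrak{gl}_n$ has height $2n-2$, yet its invariants form a polynomial ring for every $p$. We have not tried to optimize $N$ or $(*)$. We do not prove a converse for binary forms, for cubic forms, or for irreducible representations that are not Weyl modules.

\smallskip

The converse starts from the method of Garibaldi and Guralnick \cite{GG}. They prove that $\g=\Lie(G)$ acts generically freely by checking that
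\[
\dim x^G+\dim V^x<\dim V
\]
for noncentral $x\in\g$ with $x^{[p]}\in\{0,x\}$. (Compare \cite{AP} for characteristic zero and \cite{GL} for group elements.) We use the amount by which this inequality holds. That amount bounds the codimension of the vectors with bad stabilizer, and if $k[V]^G$ is Cohen--Macaulay, it forces $H^j(G,k[V])$ to vanish in a long range of degrees (Section \ref{ineq.sec}). The comparison of group cohomology with depth goes back to Ellingsrud and Skjelbred \cite{ES} for finite groups.

It remains to produce cohomology in that range. For $p>h$ we do this with a complex of Troesch, which also yields Theorem \ref{positive} (Sections \ref{twist.sec} and \ref{sym.sec}). For small $p$ we use vectors whose stabilizer is finite of order divisible by $p$ (Section \ref{finite.sec}). The proof of Theorem \ref{MT} occupies Sections \ref{large.sec} and \ref{small.sec}, and Theorem \ref{forms} is proved in Section \ref{forms.sec}.

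\subsection*{Notation}
The field $k$ is algebraically closed of characteristic $p>0$. Representations are finite-dimensional and stabilizers $G_v$ are group schemes. We write $Z(G)$ for the scheme-theoretic center and $\Sym^m$ for the $m$-th symmetric power.

We follow \cite{Jantzen}. Thus $T$ is a maximal torus, $B$ is the Borel subgroup belonging to the negative roots, and $L(\la)$, $V(\la)$, $H^0(\la)$ are the irreducible, Weyl, and induced modules with highest weight $\la$. A filtration is \emph{good} if its factors are induced modules, and is a \emph{Weyl filtration} if they are Weyl modules. Duality exchanges the two notions and preserves height. The Frobenius twist of $M$ is $M^{[p]}$. We view $H^0(\la)$ as a subspace of the domain $k[G]$, so that $H^0(\la)H^0(\mu)\subseteq H^0(\la+\mu)$.

A vector $v$ is \emph{stable} if its orbit is closed and $G_v$ is finite. This is an open condition. By the Hilbert--Mumford criterion, it holds if and only if $v$ has a component of negative weight for every nontrivial cocharacter of $G$.

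%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Good filtrations and Frobenius twists}\label{twist.sec}

Let $G$ be connected reductive. The \emph{good filtration dimension} $\gfd M$ of a representation $M$ is the least $g\ge0$ such that $\Ext^i_G(V(\mu),M)=0$ for all $i>g$ and all dominant $\mu$. Taking $\mu=0$ shows that $H^i(G,M)=0$ for $i>\gfd M$. We use three standard facts.

First, $\gfd M=0$ if and only if $M$ has a good filtration \cite[II.4.16]{Jantzen}. Second, by \cite[3.4]{FP} and \cite{Mathieu},
\begin{equation}\label{tensor}
\gfd(M\ot M')\le\gfd M+\gfd M'.
\end{equation}
Third, for dominant $\la$ and each positive root $\alpha$, define the integer $n_\alpha$ by $n_\alpha p<\pair{\la+\rho,\alpha^\vee}\le(n_\alpha+1)p$. The strong linkage principle gives
\begin{equation}\label{linkage}
\gfd L(\la)\le\sum_{\alpha>0}n_\alpha,
\end{equation}
see \cite[II.6.20, II.6.21]{Jantzen}. In particular, $\gfd M$ is always finite.

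\begin{lem}\label{twist}
Let $M$ be a nonzero representation of $G$ and put $t:=\hgt M$.
\begin{enumerate}
\item\label{twist.up} If $p\ge h$, then $\gfd M^{[p]}\le t$.
\item\label{twist.top} Suppose that $G$ is simple and simply connected and that $p>h$. If $M$ has a weight $\nu$ in the root lattice with $\pair{\nu,2\rho^\vee}=t$, then $H^t(G,M^{[p]})\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
The composition factors of $M^{[p]}$ have the form $L(p\sigma)$ with $\sigma$ a dominant weight of $M$. Since $0<\pair{\rho,\alpha^\vee}<p$, the integers $n_\alpha$ for $p\sigma$ are $\pair{\sigma,\alpha^\vee}$. Their sum is at most $t$, so \eqref{linkage} gives \eqref{twist.up}.

For \eqref{twist.top}, we may compute the cohomology over $B$ \cite[II.4.7]{Jantzen}. Let $\mathfrak u$ be the Lie algebra of the unipotent radical of $B$. As $p>h$, the cohomology ring of the Frobenius kernel $B_1$ is $\Sym(\mathfrak u^*)^{[p]}$, with generators in degree $2$ \cite[II.12.12]{Jantzen}. So the Lyndon--Hochschild--Serre spectral sequence has only even rows, and reads
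\[
E_2^{a,2b}=H^a(B,\Sym^b(\mathfrak u^*)\ot M)\Rightarrow H^{a+2b}(G,M^{[p]}).
\]
A character $\chi$ with $H^a(B,\chi)\ne0$ satisfies $a\le-\pair{\chi,\rho^\vee}$ \cite[II.4.10]{Jantzen}. Every weight $\chi$ of $\Sym^b(\mathfrak u^*)\ot M$ has $\pair{\chi,\rho^\vee}\ge b-t/2$. Hence $E_2^{a,2b}=0$ unless $a+b\le t/2$. In particular, nothing lies in total degree $t+1$, so $E_2^{0,t}$ survives.

The weight $\nu$ is dominant, and its antidominant conjugate is minus a sum of $t/2$ simple roots. Therefore $\Sym^{t/2}(\mathfrak u^*)\ot M$ has a nonzero vector of weight $0$. This module has no weight $\chi$ with $\pair{\chi,\rho^\vee}<0$, so the vector is fixed by $B$. Thus $E_2^{0,t}\ne0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Symmetric powers and Theorem \ref{positive}}\label{sym.sec}

Let $W$ be a vector space and $m\ge1$. Put
\[
C^i:=\bigoplus\Sym^{a_0}W\ot\cdots\ot\Sym^{a_{p-1}}W,
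\]
where the sum is over the tuples with $\sum a_j=pm$ and $\sum ja_j=i$. Put $D^{2i}:=C^{pi}$ and $D^{2i+1}:=C^{pi+1}$. Troesch \cite{Troesch} constructed an exact sequence of $\mathrm{GL}(W)$-modules
\begin{equation}\label{troesch}
0\to(\Sym^mW)^{[p]}\to D^0\to D^1\to\cdots\to D^{\ell}\to0,\qquad \ell=(2p-2)m.
\end{equation}
See also \cite[\S3]{Touze}, and \cite[\S8]{FS} for the earlier case $p=2$. A tuple with only one nonzero entry has $\sum ja_j$ divisible by $p$. Consequently, \emph{$D^\ell=\Sym^{pm}W$, while $D^{\ell-1}$ is a sum of tensor products of symmetric powers of degree less than $pm$.}

Touz\'e \cite{Touze} used \eqref{troesch} to compute the cohomology of Frobenius twists. We use it in the opposite direction, to learn about the last term from the first.

\begin{prop}\label{sym}
Suppose that $p\ge h$ and that $W\ne0$ has a good filtration. Put $e:=\max\{0,\hgt W-2p+2\}$.
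\begin{enumerate}
\item\label{sym.up} For all $i\ge0$, we have $\gfd\Sym^iW\le ei/p$.
\item\label{sym.top} Suppose that $G$ is simple and simply connected, $p>h$, and $e>0$. If $m\ge1$ annihilates the weight lattice modulo the root lattice, then $H^{me}(G,\Sym^{pm}W)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove \eqref{sym.up} by induction on $i$, the cases $i\le1$ being clear. If $p\nmid i$, then $\Sym^iW$ is a direct summand of $W\ot\Sym^{i-1}W$ and \eqref{tensor} applies.

So let $i=pm$, and suppose that $g:=\gfd\Sym^{pm}W$ exceeds $me$. Choose $\mu$ such that $\Ext^g_G(V(\mu),\Sym^{pm}W)\ne0$. The resolution \eqref{troesch} gives a spectral sequence
\begin{equation}\label{ss}
E_1^{a,b}=\Ext^b_G(V(\mu),D^a)\Rightarrow\Ext^{a+b}_G(V(\mu),(\Sym^mW)^{[p]}).
\end{equation}
By induction and \eqref{tensor}, each tensor product of smaller symmetric powers occurring in $D^a$ has $\gfd$ at most $me$. So $E_1^{a,b}=0$ if $a>\ell$ or $b>g$, and also $E_1^{\ell-1,g}=0$. The nonzero term $E_1^{\ell,g}$ therefore survives, and
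\[
\gfd(\Sym^mW)^{[p]}\ge\ell+g>m(2p-2+e)\ge m\hgt W=\hgt\Sym^mW.
\]
This contradicts Lemma \ref{twist}\eqref{twist.up}.

For \eqref{sym.top}, take $\mu=0$ in \eqref{ss}. Lemma \ref{twist}\eqref{twist.top} applies to $\Sym^mW$ and shows that the abutment is nonzero in degree $m\hgt W=\ell+me$. By \eqref{sym.up} and \eqref{tensor}, $E_1^{a,b}=0$ for $b>me$. The only remaining term of that total degree is $E_1^{\ell,me}=H^{me}(G,\Sym^{pm}W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Apply Proposition \ref{sym}\eqref{sym.up} to $W=V^*$, for which $e=0$. It shows that $k[V]=\Sym(W)$ has a good filtration. By Hashimoto's theorem \cite{Hashimoto} quoted in the introduction, $k[V]^G$ is strongly $F$-regular, and so Cohen--Macaulay.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The codimension of the vectors with bad stabilizer}\label{ineq.sec}

From now on $G$ is simple and simply connected. Passing to the simply connected cover does not change the ring of invariants.

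By a \emph{test element} we mean an $x$ of one of the following three kinds, each of which comes with a subspace $V^x$ of $V$.
\begin{enumerate}
\item[(a)] An element of $G(k)$ of order $p$. Here $V^x$ is its fixed space.
\item[(b)] A nonzero element of $\g$ with $x^{[p]}=0$. Here $V^x$ is its kernel.
\item[(c)] A nontrivial cocharacter of $G$. Here $V^x$ is the sum of its weight spaces of nonnegative weight.
\end{enumerate}
Write $x^G$ for the conjugacy class of $x$. We consider the inequality of \cite[\S2]{GG} with a margin $c$:
\begin{equation}\label{mother}
\dim x^G+\dim V^x\le\dim V-c.
\end{equation}

\begin{prop}\label{vanish}
Suppose that \eqref{mother} holds for every test element $x$. If $k[V]^G$ is Cohen--Macaulay, then $H^j(G,k[V])=0$ for $1\le j\le c-\dim G-2$.
\end{prop}

Put $X:=\Spec k[V]^G$ and let $\pi\colon V\to X$ be the quotient map. Recall that $\pi$ takes closed invariant sets to closed sets, and that the fiber through a stable vector is a single orbit. The action on the stable vectors is proper \cite[Cor.~2.5]{MFK}. So if $f$ is an invariant such that $V_f$ consists of stable vectors, then the stack $[V_f/G]$ has finite diagonal, and its coarse moduli space is $X_f$ \cite[8.3.2, 9.1.4]{Alper}.

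\begin{proof}
We may assume that $c\ge\dim G+3$. There are finitely many unipotent classes in $G$ and nilpotent classes in $\g$, and the cocharacters of $T$ give only finitely many subspaces $V^x$. Each set $G\cdot V^x$ has dimension at most $\dim x^G+\dim V^x$. So the closure $Z$ of the union of all the $V^x$ has codimension at least $c$.

Every $v$ in $U:=V\setminus Z$ is stable, by (c). By (a) and (b), $G_v$ contains neither $\mathbb Z/p$ nor $\alpha_p$, so it is linearly reductive \cite[IV, \S3, 3.6, 3.7]{DG}. Put $Y:=X\setminus\pi(Z)$. Then $U=\pi^{-1}(Y)$ and $\dim X=\dim V-\dim G$, whence
\[
\codim_X\pi(Z)\ge c-\dim G.
\]

Let $f$ be an invariant vanishing on $Z$. For a stack with finite inertia and linearly reductive stabilizers, pushforward of quasi-coherent sheaves to the coarse space is exact \cite[Th.~3.2]{AOV}. Thus taking invariants is exact on $G$-equivariant $k[V]_f$-modules, and $H^i(G,k[V]_f)=0$ for $i>0$.

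Choose finitely many invariants with common zero set $\pi(Z)$, and let $\check C$ be the \v Cech complex of the resulting affine cover of $U$. Its terms are $G$-acyclic, and $\check C^G$ is a \v Cech complex for $Y$. So the hypercohomology of $G$ with coefficients in $\check C$ is $H^*(Y,\cO_Y)$. On the other hand, since $\codim Z\ge c$, the cohomology of $\check C$ is $k[V]$ in degree $0$ and zero in degrees $1,\dots,c-2$. Therefore
\[
H^j(G,k[V])\cong H^j(Y,\cO_Y)\cong H^{j+1}_{\pi(Z)}(X,\cO_X)\qquad\text{for }1\le j\le c-2.
\]
If $X$ is Cohen--Macaulay, the last group vanishes when $j+1<\codim_X\pi(Z)$.
\end{proof}

Let $r(V)$ be the minimum of $\dim V-\dim V^x$ over all test elements. Then \eqref{mother} holds with $c=r(V)-\dim G$, and we obtain the form of the proposition that we will use.

\begin{cor}\label{criterion}
If $H^j(G,k[V])\ne0$ for some $j$ with $1\le j\le r(V)-2\dim G-2$, then $k[V]^G$ is not Cohen--Macaulay.$\hfill\qed$
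\end{cor}

We next bound $\dim V^x$ in cases (a) and (b). For a fundamental weight $\omega$, write $P_\omega$ for the corresponding maximal parabolic subgroup. The sections $H^0(\omega)$ embed $G/P_\omega$ in projective space \cite[II.8.5]{Jantzen}.

\begin{lem}\label{kernel}
The scheme-theoretic kernel of the action of $G$ on $G/P_\omega$ is $Z(G)$.
\end{lem}

\begin{proof}
Each Weyl group orbit of roots spans the rational weight space and is closed under negation, so it contains a root that is not a root of $P_\omega$. The intersection of the Weyl group conjugates of $P_\omega$ therefore has Lie algebra $\Lie(T)$, and so has identity component $T$. It follows that the identity component of the kernel is diagonalizable. Being normal in $G$, it is central. The $k$-points of the kernel form a proper normal subgroup of $G(k)$, so they are central too.
\end{proof}

\begin{lem}\label{rank}
Suppose that $\la-\omega$ is dominant, and let $V$ be $H^0(\la)$ or its dual. If $x\in G(k)$ is unipotent and $\ne1$, or $x\in\g$ is nilpotent and $\ne0$, then
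\[
\dim V-\dim V^x\ge\tfrac12\dim H^0(\la-\omega).
\]
\end{lem}

\begin{proof}
Let $\delta$ denote the operator $x-1$ or $x$, respectively. The left side is the rank of $\delta$ on $H^0(\la)$. On $H^0(\omega)$, the operator $\delta$ is nilpotent, and it is nonzero by Lemma \ref{kernel}. Choose nonzero $a,b\in H^0(\omega)$ with $\delta a\ne0$ and $\delta b=0$.

Let $\varphi\in H^0(\la-\omega)$. If $\delta(b\varphi)=0$, then $\delta\varphi=0$, and so $\delta(a\varphi)=(\delta a)\varphi$. Hence $\varphi\mapsto(\delta(a\varphi),\delta(b\varphi))$ embeds $H^0(\la-\omega)$ in the sum of two copies of the image of $\delta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cohomology from finite stabilizers}\label{finite.sec}

Let $K$ be the kernel of the action of $Z(G)$ on $V$.

\begin{lem}\label{stab}
Let $v\in V$ be stable, and suppose that $H:=G_v/K$ is \'etale. If $H^j(H,k)\ne0$, then $H^j(G,k[V])\ne0$.
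\end{lem}

\begin{proof}
Since $K$ is linearly reductive and acts trivially, $k[V]$ has the same cohomology for $G$ and for $\bar G:=G/K$. Having an \'etale stabilizer is an open condition. So, over a neighborhood of $\pi(v)$, the stack $[V/\bar G]$ is separated and Deligne--Mumford, with coarse space that neighborhood.

Let $A$ be the henselization of $X$ at $\pi(v)$. By the local structure theorem for such stacks \cite[Lemma 2.2.3 and its proof]{AV}, the base change to $A$ is $[\Spec R/H]$, where $R$ is a local $k$-algebra with residue field $k$. Flat base change gives
\[
H^j(G,k[V])\ot_{k[X]}A\cong H^j(H,R).
\]
The maps $k\to R\to k$ make $k$ a direct summand of the $H$-module $R$, so the right side is nonzero.
\end{proof}

The following facts about finite groups are well known.

\begin{lem}\label{chern}
Let $H$ be a finite group and let $u\in H$ have order $p$.
\begin{enumerate}
\item\label{chern.perm} If $H$ acts on a finite set on which $u$ has exactly $q\ge1$ cycles of length $p$, then $H^{2q(p-1)}(H,k)\ne0$.
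\item\label{chern.syl} If $\pair u$ is a Sylow subgroup of $H$, then $H^{2p-2}(H,k)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta$ generate $H^2(\pair u,\F_p)$; it is not nilpotent. In \eqref{chern.perm}, the mod $p$ total Chern class of the complex permutation representation of $H$ restricts on $\pair u$ to $\prod_{i\in\F_p}(1+i\beta)^q=(1-\beta^{p-1})^q$. In \eqref{chern.syl}, the cohomology of $H$ consists of the invariants of $N_H(\pair u)$ in the cohomology of $\pair u$, and $\beta^{p-1}$ is invariant.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Theorem \ref{MT} for $p>h$}\label{large.sec}

In this section and the next, $G$ has rank at least $2$, $V$ has a Weyl filtration, and $t:=\hgt V$. Constants, and the meaning of ``large'', depend only on the root system.

If $t\ge2h$, then condition \eqref{MT.ht} of Theorem \ref{MT} forces $p>h$, so it implies \eqref{MT.good} by Theorem \ref{positive}. We have already noted that \eqref{MT.good}$\Rightarrow$\eqref{MT.F}$\Rightarrow$\eqref{MT.CM}. Our task is therefore to show: \emph{if $t$ is large and $t>2p-2$, then $k[V]^G$ is not Cohen--Macaulay.}

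A weight at which the height is attained is maximal among the weights of $V$, so the corresponding factor of a Weyl filtration can be placed at the bottom \cite[II.4.16, II.4.19]{Jantzen}. Thus $V$ has a submodule
\[
V_0\cong H^0(\la)^*\quad\text{with}\quad\pair{\la,2\rho^\vee}=t.
\]
Let $\omega$ be a fundamental weight whose coefficient in $\la$ is largest. Fix a Euclidean norm invariant under the Weyl group. Both $|\la|$ and the coefficient of $\omega$ lie between positive constant multiples of $t$. Because the inverse of an indecomposable Cartan matrix has positive entries, there is a constant $\kappa>0$ such that
\begin{equation}\label{angle}
\pair{\sigma,\mu}\ge\kappa|\sigma||\mu|
\end{equation}
for all dominant weights $\sigma$ and dominant real coweights $\mu$.

\begin{lem}\label{quadratic}
There is a constant $\varepsilon>0$ such that $r(V)\ge\varepsilon t^2$ for large $t$, in every characteristic.
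\end{lem}

\begin{proof}
As $V_0^x=V_0\cap V^x$, we have $r(V)\ge r(V_0)$. The weights of $H^0(\la)$ are the weights congruent to $\la$ modulo the root lattice that lie in the convex hull of the Weyl group orbit of $\la$. By \eqref{angle}, that hull contains the ball of radius $\kappa|\la|$ about $0$. Since the rank is at least $2$, for large $t$ every open half of this ball contains at least a positive constant times $t^2$ of these weights. This handles test elements of kind (c).

The same count bounds $\dim H^0(\la-\omega)$ from below, so Lemma \ref{rank} handles kinds (a) and (b).
\end{proof}

\begin{prop}
Theorem \ref{MT} holds for $p>h$.
\end{prop}

\begin{proof}
Let $m$ be the index of the root lattice in the weight lattice. If $t>2p-2$, then Proposition \ref{sym}\eqref{sym.top} with $W=V^*$ gives $H^j(G,k[V])\ne0$ for $j=m(t-2p+2)$. Here $1\le j\le mt$. For large $t$ we have $mt\le\varepsilon t^2-2\dim G-2$, so Lemma \ref{quadratic} and Corollary \ref{criterion} finish the proof.
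\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Theorem \ref{MT} for the remaining primes}\label{small.sec}

Suppose now that $p\le h$. Put $P:=P_\omega$ and fix $u\in G(\bar\F_p)$ of order $p$.

\begin{lem}\label{points}
There is a finite set $\Sigma\subset G(\bar\F_p)$ with $u\Sigma=\Sigma$ such that:
\begin{enumerate}
\item\label{points.inj} $\Sigma$ maps injectively to $G/P$;
\item\label{points.stab} the pointwise stabilizer of its image is $Z(G)$; and
\item\label{points.cell} for every Borel subgroup $B'$, the open $B'$-orbit in $G/B$ contains $gB$ for some $g\in\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
These properties are preserved by field extension, so take $k=\bar\F_p$. We add cosets $\pair ug$ to $\Sigma$ one at a time. Since $u$ acts nontrivially on $G/P$, at each step the $g$ that preserve \eqref{points.inj} form a dense open set.

By Lemma \ref{kernel}, the stabilizers of the points of a dense open subset of $G/P$ intersect in $Z(G)$. So while \eqref{points.stab} fails, we can choose $g$ to shrink the pointwise stabilizer. The Borel subgroups violating \eqref{points.cell} form a closed subset of the flag variety, and while it is nonempty we can choose $g$ to shrink it. Both processes stop, by the noetherian property.
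\end{proof}

There are only finitely many pairs $(p,\omega)$ to consider. Fixing $u$ and $\Sigma$ for each of them, we may treat $s:=|\Sigma|$ as bounded by a constant. Define $v\in V_0=H^0(\la)^*$ by
\[
v(\varphi):=\sum_{g\in\Sigma}\varphi(g).
\]
It is fixed by $u$. We recover $\Sigma$ from $v$ by Sylvester's method of catalecticants.

\begin{lem}\label{waring}
For large $t$, the vector $v$ is stable and $G_v$ preserves the image of $\Sigma$ in $G/P$, viewed as a reduced subscheme.
\end{lem}

\begin{proof}
Take $t$ so large that $\la-2s\omega$ is dominant. For $g\in\Sigma$, choose a product $f_g$ of $s$ elements of $H^0(\omega)$ that is nonzero at $g$ and vanishes on the rest of $\Sigma$. Multiplying $f_g$ by an element of $H^0(\la-2s\omega)$ that is nonzero at $g$, we see that the evaluations at the points of $\Sigma$ are linearly independent on $H^0(\la-s\omega)$. So the kernel of the map of $G_v$-modules
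\[
H^0(s\omega)\to H^0(\la-s\omega)^*,\qquad f\mapsto(\psi\mapsto v(f\psi)),
\]
consists of the $f$ that vanish on $\Sigma$. A reduced set of $s$ points in projective space is cut out, as a scheme, by forms of degree $s$. This proves the second claim.

Let $\mu$ be a nontrivial cocharacter, with dominant conjugate $\mu^+$. Choose a maximal torus containing the image of $\mu$, and a Borel subgroup $B'$ containing that torus whose roots are nonnegative on $\mu$. Let $\psi\in H^0(\la-s\omega)$ be a highest weight vector for $B'$. Its $\mu$-weight is $\pair{\la-s\omega,\mu^+}$. Its zero set is $B'$-invariant, so $\psi(g)\ne0$ for some $g\in\Sigma$ by Lemma \ref{points}\eqref{points.cell}. Then $v(f_g\psi)\ne0$. By \eqref{angle}, each $\mu$-weight occurring in $f_g\psi$ is at least
\[
(\kappa|\la|-2s|\omega|)\,|\mu^+|,
\]
which is positive for large $t$. So $v$ has a component of negative $\mu$-weight, and $v$ is stable.
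\end{proof}

Decompose $V$ into eigenspaces for $Z(G)$. These are submodules, and one of them contains $V_0$. Let $v'$ be the sum of $v$ and a nonzero $u$-fixed vector from each of the other nonzero eigenspaces. Then $v'$ is stable, $u\in G_{v'}\subseteq G_v$, and $G_{v'}\cap Z(G)=K$.

By Lemmas \ref{waring} and \ref{points}\eqref{points.stab}, $G_{v'}/K$ embeds in the symmetric group on $s$ letters. In particular it is \'etale, and $u$ has $s/p$ cycles of length $p$. Lemmas \ref{chern}\eqref{chern.perm} and \ref{stab} give $H^j(G,k[V])\ne0$ for some $j$ with $1\le j<2s$. As $s$ is bounded, Lemma \ref{quadratic} and Corollary \ref{criterion} show that $k[V]^G$ is not Cohen--Macaulay for large $t$. Theorem \ref{MT} is now proved for all $p$.$\hfill\qed$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Example: forms of degree $d$}\label{forms.sec}

We now prove Theorem \ref{forms}. Let $G=\SL_n$, so $h=n$, and let $V$ be the space of forms of degree $d$, where $n\ge3$ and $d\ge4$. It is an induced module of height $d(n-1)$, and it is also a Weyl module if $p>d$.

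Put $b:=\binom{n+d-2}{d-1}$, the number of monomials of degree $d-1$. For $n,d\ge6$ we have $b\ge\binom{n+d-2}5$, while the right side of $(*)$ is at most $(n+d)^4$. For fixed $n\ge3$, $b$ grows at least quadratically in $d$, and for fixed $d\ge4$ it grows at least cubically in $n$. So $(*)$ fails for only finitely many pairs. We assume $(*)$ for the rest of the section.

\begin{lem}\label{forms.r}
We have $r(V)\ge b/\min(n,d)\ge dn^2$.
\end{lem}

\begin{proof}
For test elements of kinds (a) and (b), Lemma \ref{rank} gives the lower bound $b/2$.

For a nontrivial cocharacter, choose variables that are weight vectors, and let $-w<0$ be the least of their weights. Every monomial of degree $d-1$ and weight less than $w$ yields a monomial of degree $d$ and negative weight, on multiplication by a fixed variable of weight $-w$. Let $\theta$ be the proportion of the monomials of degree $d-1$ that have weight less than $w$.

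The $n$ cyclic shifts of a monomial have total weight $0$, so $\theta\ge1/n$. The monomials of degree $d-1$ have average weight $0$, and each has weight at least $-(d-1)w$. So $0\ge(1-\theta)w-\theta(d-1)w$, that is, $\theta\ge1/d$.
\end{proof}

Since $d\ge4$, a smooth hypersurface of degree $d$ in $\PP^{n-1}$ has a finite \'etale stabilizer in $\PGL_n$ in every characteristic \cite[Th.~1.6, 1.7]{Benoist}. If $F$ is its equation, then $G_F/K$ embeds in that stabilizer. Moreover $F$ is stable, because all stabilizers are finite on the complement of the discriminant. We use this twice below.

\begin{prop}\label{wild}
If $p\le d$, there is a stable $F\in V$ such that $G_F/K$ is \'etale and has a Sylow $p$-subgroup of order $p$.
\end{prop}

\begin{proof}
Call the variables $y,z,x_3,\dots,x_n$, and put $R:=k[z,x_3,\dots,x_n]$, graded by degree. Let $u\in G$ send $y$ to $y+z$ and fix $R$. Write $d=qp+i_0$ with $q\ge1$ and $0\le i_0<p$, and put $\eta:=y^p-yz^{p-1}$. Then $V^u$ consists of the forms
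\[
F=A_0+A_1\eta+\cdots+A_q\eta^q,\qquad A_i\in R_{d-ip}.
\]
We claim that a generic $F\in V^u$ has the required properties. Stability and \'etaleness are open conditions, so for those two it is enough to find one example.

\subsubsection*{An example when $p\mid d$}
We show that a generic $F\in V^u$ is smooth. It does not vanish at the point where $y$ is the only nonzero coordinate, because the constant $A_q$ is nonzero. At any other point of the hyperplane $z=0$, being singular imposes at least $n-1$ linear conditions on $F$, as one sees by varying $A_0$; that hyperplane has dimension $n-2$. On the chart $z=1$, which has dimension $n-1$, the space $V^u$ contains $1,x_3,\dots,x_n$, and $y^p-y$. So being singular at a given point of the chart imposes $n$ conditions. Hence the singular forms are not dense in $V^u$.

\subsubsection*{An example when $p\nmid d$}
Take distinct $c_1,\dots,c_q\in k$ and put
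\[
f:=z^{i_0}\prod_{i=1}^q(\eta-c_iz^p),\qquad F:=f+x_3^d+\cdots+x_n^d.
\]
The binary form $f$ has at least $qp\ge3$ simple roots, and all its roots have multiplicity less than $d/2$.

An element of $\mathfrak{gl}_2$ that kills $f$ has every simple root of $f$ as an eigenvector. So it is a scalar, and it is zero because $p\nmid d$. Thus $\partial_yf$ and $\partial_zf$ satisfy no nontrivial relation with coefficients linear in $y,z$, and hence none with constant coefficients. Sorting terms by their degree in $x_3,\dots,x_n$, we conclude that the partial derivatives of $F$ satisfy no nontrivial relation with linear coefficients. That is, $\g_F=0$, and $G_F$ is finite and \'etale.

Suppose that the orbit of $F$ is not closed. By Kempf's theorem \cite[3.4, 3.5]{Kempf}, there is a nontrivial cocharacter $\mu$ for which $F$ has only nonnegative weights and whose parabolic subgroup contains $G_F(k)$. Let $S\subseteq G_F(k)$ be the group of matrices $\mathrm{diag}(\zeta,\zeta,\zeta_3,\dots,\zeta_n)$ of determinant $1$ whose entries are $d$-th roots of unity. Its order is prime to $p$, so after conjugating $\mu$ within its parabolic subgroup we may assume that $\mu$ commutes with $S$.

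Since $d\ge4$, the characters $\zeta,\zeta_3,\dots,\zeta_n$ of $S$ are distinct. So $\mu$ acts on each $x_i$ with some weight $w_i$, and on some basis $y',z'$ of $ky+kz$ with weights $w_1,w_2$. The terms $x_i^d$ show that $w_i\ge0$ for $i\ge3$, whence $w_1+w_2\le0$. Now $f$ involves a monomial $(y')^i(z')^{d-i}$ with $i<d/2$ and another with $i>d/2$. Both have nonnegative weight, and $d(w_1+w_2)/2$ is a proper convex combination of these two weights. So both weights are zero, which gives $w_1=w_2=0$ and then $w_i=0$ for all $i$. This contradiction shows that $F$ is stable.

\subsubsection*{The Sylow subgroup}
Let $F\in V^u$ be generic, and suppose that $\pair u$ is not a Sylow subgroup of $G_F(k)$. Then $F$ is fixed by a $p$-element $g\notin\pair u$ that normalizes, and hence centralizes, $\pair u$. Such a $g$ is unipotent and preserves the kernel $R_1$ and the image $kz$ of $u-1$ on linear forms. So $gz=z$ and $gy=y+L$ for some $L\in R_1$. Then $g\eta=\eta+M$ with $M:=L^p-Lz^{p-1}$. Comparing the terms of $gF$ and $F$ of degree $0$ in $\eta$ gives
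\begin{equation}\label{constant}
(g-1)A_0+\sum_{i=1}^q(gA_i)M^i=0.
\end{equation}
We count the pairs $(g,F)$ that satisfy this equation.

If $g$ is nontrivial on $R_1$, apply Lemma \ref{rank} to $\SL_{n-1}$ acting on $R_d$. By $(*)$, the number of linear conditions that \eqref{constant} imposes on $F$ is at least
\[
\tfrac12\dim R_{d-1}=\frac{(n-1)b}{2(n+d-2)}>n(n-1).
\]
These $g$ depend on at most $n(n-1)$ parameters, so none of them fixes a generic $F$.

If $g$ is trivial on $R_1$, then $M\ne0$ because $L\notin\F_pz$, and \eqref{constant} becomes $A_1+A_2M+\cdots+A_qM^{q-1}=0$. For $q=1$ this says $A_1=0$, which is false for generic $F$. For $q\ge2$ it imposes $\dim R_{d-p}\ge\dim R_2>n-1$ conditions, while $L$ depends on $n-1$ parameters. Again no such $g$ fixes a generic $F$.

So $\pair u$ is a Sylow subgroup of $G_F(k)$. As $K(k)$ has order prime to $p$, the proposition follows.
\end{proof}

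\begin{proof}[Proof of Theorem \ref{forms}]
If $d(n-1)\le2p-2$, then $p>d$ and $p\ge n$, so Theorem \ref{positive} applies.

Suppose that $d(n-1)>2p-2$. By Lemma \ref{forms.r} and Corollary \ref{criterion}, it suffices to show that $H^j(G,k[V])\ne0$ for some $j$ with $1\le j\le(d-2)n^2$.

If $p\le d$, we may take $j=2p-2$, by Proposition \ref{wild} and Lemmas \ref{chern}\eqref{chern.syl} and \ref{stab}.

If $d<p\le n$, let $F:=x_1^d+\cdots+x_n^d$, which is smooth. Its Hessian is a nonzero multiple of $(x_1\cdots x_n)^{d-2}$, so $G_F/K$ permutes the $n$ coordinate hyperplanes. As $p$ is odd, $G_F$ contains a cyclic permutation of $p$ of the variables. Lemmas \ref{chern}\eqref{chern.perm} and \ref{stab} again allow $j=2p-2$.

In both of these cases, $j<2\max(n,d)\le(d-2)n^2$.

Finally, if $p>\max(n,d)$, then $V^*$ has a good filtration and $p>h$. Proposition \ref{sym}\eqref{sym.top} with $m=n$ allows $j=n(d(n-1)-2p+2)$, which is positive and less than $(d-2)n^2$.
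\end{proof}

\end{document}
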